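\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\va}{\varepsilon}
\newcommand{\dv}{\,\mathrm{dvol}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}

\begin{document}
\title{\textbf{Locally generic noncompactness of conformal metrics with constant $Q$-curvature}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that generic compactness and generic finiteness are false for the constant $Q$-curvature equation. Every closed five-manifold carries a nonempty open set of smooth metrics in which a generic metric is conformal to infinitely many nondegenerate metrics with the same positive constant $Q$-curvature and with volumes tending to infinity. The conformal factors blow up along a whole hypersurface and converge elsewhere to a solution of an obstacle problem for the Paneitz operator. In particular, the energy bound of Li and Xiong has no local version in dimension five, and its hypothesis on the Green's function cannot be replaced by a genericity assumption. The solutions are built from elastically deformed $D_4$ lattices of bubbles.
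\end{abstract}

\section{Introduction}

On a closed Riemannian manifold $(M,g)$ of dimension $n\ge5$, the $Q$-curvature \cite{Bra} and the Paneitz operator \cite{Pan} are
\begin{align*}
Q_g&=-\frac{\Delta_gR_g}{2(n-1)}+\frac{n^3-4n^2+16n-16}{8(n-1)^2(n-2)^2}R_g^2-\frac{2|Ric_g|^2}{(n-2)^2},\\
P_gu&=\Delta_g^2u-\Div_g\Big[\Big(\frac{(n-2)^2+4}{2(n-1)(n-2)}R_gg-\frac4{n-2}Ric_g\Big)\nabla u\Big]+\frac{n-4}2Q_gu .
\end{align*}
Up to scaling, the conformal metrics of constant positive $Q$-curvature are the metrics $u^{4/(n-4)}g$ with
\begin{equation}\label{eq:main}
P_gu=u^{\frac{n+4}{n-4}},\qquad u>0\quad\text{on }M.
\end{equation}
We call a solution \emph{nondegenerate} if the linearized equation has trivial kernel. Solutions exist under the positivity assumptions of Gursky--Malchiodi \cite{GM} and Hang--Yang \cite{HY}; see also M. Li \cite{MLi}. Under those assumptions
\begin{equation}\label{eq:pos}
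P_g\text{ is invertible and its Green's function is positive.}
\end{equation}

For the Yamabe equation, the study of the full set of solutions goes back to Schoen \cite{Sch}. Apart from the round sphere, this set is compact for $n\le24$ by Khuri--Marques--Schoen \cite{KMS}, given the positive mass theorem. For $n\ge25$ it can be noncompact, by Brendle \cite{Bre} and Brendle--Marques \cite{BM}, and the volumes can be unbounded, by Gong--Li \cite{GL}. Such metrics are exceptional. In every dimension compactness holds for an open and dense set of metrics (Li--Zhang \cite{LZ}, Marques \cite{Mar}), and a generic conformal class of positive type contains only finitely many solutions \cite{KMS}.

Under \eqref{eq:pos}, equation \eqref{eq:main} behaves in a similar way. Li--Xiong \cite{LX} proved an $H^2$ bound for all solutions if $n\le9$ or $g$ is locally conformally flat. They proved compactness if in addition the mass is positive, or if $n\ge8$ and the Weyl tensor has no zeros; see also G. Li \cite{GLi}. Gong--Kim--Wei \cite{GKW1} extended compactness to $n\le24$. For $n\ge25$, noncompact examples are due to Wei--Zhao \cite{WZ}, and examples with unbounded volumes to Caju--Silva Santos \cite{CS}. Higher order equations are treated in \cite{MP,GKW2,GKW3}. Thus, among the metrics satisfying \eqref{eq:pos}, the volumes are bounded for an open and dense set, in every dimension.

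Condition \eqref{eq:pos} is global, and no such condition is needed in the local theory of the Yamabe equation. Li and Xiong \cite[Section 1]{LX} left open whether their $H^2$ bound holds, as an interior estimate, for solutions on an open subset of $M$. One may ask for much less: are the volumes of the solutions of \eqref{eq:main} bounded at least when $g$ is generic? Both questions have negative answers. Spaces of metrics carry the $C^\infty$ topology.

\begin{thm}\label{thm:1}
Let $M$ be a closed connected smooth manifold of dimension five. There are a nonempty open set $\cU$ of smooth metrics on $M$ and a dense $G_\delta$ subset $\mathcal G$ of $\cU$ such that, for every $g\in\mathcal G$, equation \eqref{eq:main} has nondegenerate solutions $u_1,u_2,\dots$ with
\[
\mathrm{vol}(M,u_i^4g)=\int_Mu_i^{10}\dv_g\to\infty .
\]
\end{thm}

So on no closed five-manifold is the set of solutions finite, compact, or bounded in $H^2$ for a generic metric. To our knowledge, unbounded volumes were known before only for $n\ge25$ and only for specially constructed metrics. The next theorem describes the blow up.

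\begin{thm}\label{thm:2}
The sets $\cU$ and $\mathcal G$ can be chosen as follows. To each $g\in\cU$ there correspond an embedded four-torus $\Sigma_g\subset M$, a probability measure $m_g$ with smooth positive density on $\Sigma_g$, and $v_g\in C^2(M)$ such that
\[
v_g=0\ \text{ on }\Sigma_g,\qquad v_g>0\ \text{ on }M\setminus\Sigma_g,\qquad P_gv_g-v_g^9\ \text{ is a positive measure on }\Sigma_g .
\]
For $g\in\mathcal G$, the solutions in Theorem \ref{thm:1} can be chosen so that $u_i\to v_g$ in $L^1(M)$ and locally uniformly on $M\setminus\Sigma_g$, and the normalized volume measures of $u_i^4g$ converge weakly to $m_g$.
\end{thm}

\begin{cor}\label{cor:local}
For $g\in\mathcal G$, the solutions of \eqref{eq:main} are unbounded in $H^2(\Omega)$ for every open set $\Omega$ that meets $\Sigma_g$. Hence there is no interior $H^2$ estimate for positive solutions of $P_gu=u^9$.
\end{cor}

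We make no claim about dimensions $n\ge6$, about the metrics in $\cU\setminus\mathcal G$, or about coercivity of $P_g$ for $g\in\cU$.

The mechanism is as follows. A small bubble is in equilibrium only where the rest of the solution vanishes to first order. A nonnegative supersolution $v$ of a fourth order equation can vanish to first order along a hypersurface, as in the biharmonic obstacle problem \cite{CF}, and this can persist under perturbation of the metric. We replace the measure $P_gv-v^9$ by $N^4$ bubbles placed on a deformed lattice. The deformation is found from an elliptic system whose energy density is an Epstein zeta function. An inequality for the same zeta function keeps the solution positive between the bubbles.

We do not invert the linearized equation at this configuration. Instead we average the reduced energy over all translates of the lattice. This produces a functional of smooth functions, from which we obtain solutions up to an error $O(N^{-K})$ for any $K$. A perturbation of the metric that is small in $C^\infty$ then makes them exact and nondegenerate, and Baire's theorem finishes the proof.

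Several ingredients come from elsewhere. The number of bubbles was used as a parameter by Wei--Yan \cite{WY}, and bubbles on lattices appear in Li--Wei--Xu \cite{LWX}. Approximation to high order in the presence of small eigenvalues follows Malchiodi--Montenegro \cite{MM}. Derivatives of Epstein zeta functions were computed by symmetry in Sarnak--Str\"ombergsson \cite{SS} and Coulangeon \cite{Cou}. Lowering a curvature by small deformations is in the spirit of Lohkamp \cite{Loh}. The use of Baire's theorem is modeled on Newhouse \cite{New} and Irie--Marques--Neves \cite{IMN}.

Section \ref{s:pre} collects the tools. In Section \ref{s:limit} we solve the limit problem for an open set of metrics. Section \ref{s:lattice} contains the reduction for a lattice of bubbles, and Section \ref{s:approx} the construction of positive approximate solutions. The theorems are proved in Section \ref{s:final}. The appendix proves the facts that we need about $D_4$.

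\section{Preliminaries}\label{s:pre}

From now on $n=5$, so the equation is $P_gu=u^9$ and
\begin{equation}\label{eq:form}
\begin{split}
\langle P_gu,\psi\rangle=\int_M\Big[&\Delta u\Delta\psi+\big(\tfrac{13}{24}Rg-\tfrac43Ric\big)(\nabla u,\nabla\psi)\\
&-\tfrac1{16}R\,\Delta(u\psi)+\big(\tfrac{89}{2304}R^2-\tfrac19|Ric|^2\big)u\psi\Big]\dv_g .
\end{split}
\end{equation}
We put $J_g(u)=\frac12\langle P_gu,u\rangle-\frac1{10}\int u^{10}\dv_g$. These expressions extend holomorphically to complex $u$ and to complex symmetric tensors $g$ close to a Riemannian metric. The fundamental solution of $\Delta^2$ on $\R^5$ is $\alpha|x|^{-1}$, where $\alpha=1/(16\pi^2)$.

Let $D_4=\{k\in\mathbb Z^4:\sum k_i\text{ is even}\}$, $\Lambda=2^{-1/4}D_4$ and $T=\R^4/\Lambda$. The torus $T$ has volume one. We work with an embedded collar $\cC=T\times(-3t_0,3t_0)\subset M$, with coordinates $x=(y,t)$, and we identify $T$ with $\Sigma=T\times\{0\}$. A cutoff $\chi(t)$ is fixed, equal to $1$ for $|t|\le t_0$ and supported in $|t|<2t_0$. The Lie derivative is denoted by $\Lie$. We use the terminology of Hamilton \cite{Ham} for tame maps.

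\subsection{Equivariant maps}

A \emph{datum} is a pair $z=(g,\sigma)$, where $g$ is a possibly complex metric on $M$ and $\sigma$ is a function on $T$. Let $\chi_1(t)$ be a cutoff compactly supported in $|t|<3t_0$ and equal to $1$ for $|t|\le2t_0$. For $\tau\in\R^4$ put
\[
\theta_\tau(y,t)=(y+\chi_1(t)\tau,t),\qquad \tau\cdot z=(\theta_\tau^*g,\sigma(\cdot+\tau)).
\]
A map $F$ from data to distributions on $T$ is \emph{equivariant} if $F(\tau\cdot z)=F(z)(\cdot+\tau)$ for smooth $z$ and small $\tau$.

\begin{lem}\label{lem:equiv}
Let $F$ be a bounded holomorphic equivariant map from a ball of $C^m$ data, with smooth center, into $H^{-m'}(T)$. On the smooth data in the concentric ball of half the radius, $F$ is a smooth tame map into $C^\infty(T)$. The constants in the tame estimates for $F$ and its derivatives depend on $F$ only through its supremum norm. The same holds if $F$ has further arguments that are functions on $T$, on which $\tau$ acts by translation, or elements of a Banach space on which $\tau$ acts trivially.
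\end{lem}

\begin{proof}
Cauchy's inequalities bound every derivative $D^jF$ on the smaller ball. The map $\tau\mapsto\tau\cdot z$ is smooth into $C^m$, and its derivatives $z_\beta$ at $0$ satisfy $\|z_\beta\|_{C^m}\le C\|z\|_{C^{m+|\beta|}}$. By equivariance, $\pa_y^\beta F(z)$ is a sum of terms $D^jF(z)[z_{\beta_1},\dots,z_{\beta_j}]$ with $\sum\beta_i=\beta$. By interpolation,
\[
\|\pa_y^\beta F(z)\|_{H^{-m'}}\le C(1+\|z\|_{C^{m+|\beta|}}).
\]
Sobolev's embedding gives the tame estimates for $F$. The same argument applies to the equivariant maps $(z,z_1,\dots,z_j)\mapsto D^jF(z)[z_1,\dots,z_j]$, and in the presence of further arguments.
\end{proof}

For a scalar holomorphic function $F$ of the datum we define three distributions $F^1,F^2,F^3$ on $T$, the last one vector valued, by
\begin{equation}\label{eq:grad}
\begin{gathered}
DF(z)[0,\varphi]=\int_TF^1\varphi,\qquad DF(z)[\Lie_{\chi\nu\pa_t}g,0]=\int_TF^2\nu,\\
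DF(z)[\Lie_{\chi X}g,\Div(\sigma X)]=\int_TF^3\cdot X .
\end{gathered}
\end{equation}
Here $\varphi,\nu$ are functions and $X$ is a vector field on $T$. Integrals and divergences on $T$ are Euclidean. The three variations change the density $\sigma$, move $\Sigma$, and reparametrize $\Sigma$.

We call $F$ \emph{invariant} if $F(\tau\cdot z)=F(z)$ for small $\tau$, and if this also holds with $\chi$ in place of $\chi_1$. In that case the $F^i$ are equivariant, so Lemma \ref{lem:equiv} applies to them, with $m$ increased by one. Taking $X$ constant in \eqref{eq:grad} gives
\begin{equation}\label{eq:noether}
\int_TF^3=0 .
\end{equation}

\subsection{Lattice sums and the Green's function}

Let $d=1/N$ with $N$ a positive integer. By Poisson summation, a function $\varphi$ on $T$, or a compactly supported function on $\R^4$, satisfies
\begin{equation}\label{eq:poisson}
\Big|d^4\sum_{y\in\tau+d\Lambda}\varphi(y)-\int\varphi\Big|\le Cd^5\|\nabla^5\varphi\|_{L^1}.
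\end{equation}
Let $\gamma$ be a symmetric $5\times5$ matrix with positive definite real part, and $|x|_\gamma=(\gamma_{ij}x^ix^j)^{1/2}$. With a cutoff $\vartheta$ equal to $1$ near the origin, define
\[
\Gamma_\gamma(x)=\lim_{\rho\to\infty}\Big(\sum_{k\in\Lambda}\frac{\vartheta(k/\rho)}{|x-(k,0)|_\gamma}-\int_{\R^4}\frac{\vartheta(y/\rho)\,dy}{|x-(y,0)|_\gamma}\Big).
\]
By \eqref{eq:poisson} the limit exists, is independent of the cutoff, and is reached with an error $O(\rho^{-2})$ for bounded $x$. Put
\[
\Gamma^*_\gamma(x)=\Gamma_\gamma(x)-|x|_\gamma^{-1},\qquad Z(\gamma)=\Gamma^*_\gamma(0).
\]
The function $\Gamma^*_\gamma$ is holomorphic in $\gamma$ and smooth away from the nonzero lattice points. The number $Z(\gamma)$ is a value of the Epstein zeta function. It depends only on the restriction of $\gamma$ to $\R^4$. We write $1$ for the identity matrix. The following lemma is proved in the appendix.

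\begin{lem}\label{lem:D4}
(i) $\Gamma_1(y,0)>Z(1)$ for all $y\in\R^4$, and $Z(1)<0$.

(ii) $Z(\gamma)=Z(1)\,|\mathbb S^3|^{-1}\int_{\mathbb S^3}|y|_\gamma^{-1}+O(|\gamma-1|^3)$ as $\gamma\to1$.
\end{lem}

Suppose that $P_{g_0}$ is invertible and that $g$ is a complex metric close to $g_0$ in $C^{20}$. We write $G$ for $P_g^{-1}$ and for its kernel with respect to $\dv_g$. Let $\rho=\mathrm{dist}(x,x')$. For $j\le5$, uniformly in $g$,
\begin{equation}\label{eq:green}
|\nabla_{x'}^jG(x,x')|\le C\rho^{-1-j},\qquad
\big|\nabla_{x'}^j\big(G(x,x')-\alpha|x-x'|_{g(x)}^{-1}\big)\big|\le C\rho^{-j-1/16},
\end{equation}
the second estimate being in local coordinates. To see this, subtract from $G(x,\cdot)$ the function $\alpha|x-\cdot|_{g(x)}^{-1}$, cut off away from $x$. The difference $H$ satisfies $|\nabla^jP_gH|\le C\rho^{-4-j}$. So $H$ is bounded in $W^{4,q}$ for a fixed $q$ slightly less than $5/4$, hence in $L^{80}$. Interior estimates on balls of radius $\rho/2$ give \eqref{eq:green}.

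\subsection{Oscillating metrics}

We shall realize negative potentials by changing the metric. Fix a smooth metric $g$. Choose a finite family of functions $\eta_i$ with $\sum\eta_i^2=1$. Near the support of $\eta_i$ choose a function $t_i$ and a symmetric two-tensor $e_i$ such that
\[
dt_i\ne0,\qquad \mathrm{tr}_g\,e_i=0,\qquad e_i(\nabla t_i,\cdot)=0,\qquad|e_i|^2=2 .
\]
After multiplying the $t_i$ by rapidly increasing constants, we also have $d(t_i\pm t_j)\ne0$ for $i\ne j$. For $f\in C^\infty(M)$ and $\omega\ge1$ put
\[
g[f,\omega]=g\exp(g^{-1}h),\qquad h=6\omega^{-2}f\sum_i\eta_i|dt_i|^{-2}\cos(\omega t_i)\,e_i .
\]
This metric has the same volume form as $g$, and it equals $g$ where $f=0$.

\begin{lem}\label{lem:ripple}
Let $f$ range over a bounded subset of $C^2$ and let $1<q<\infty$. Then $P_{g[f,\omega]}=P_g-f^2+D_1+D_2$, where for $i=1,2$ and all $j$
\[
\|D_i\|_{W^{2,q}\to W^{-2,q}}\le C\omega^{-1}\|f\|_{C^2}^i,\qquad
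|\langle D_1u,u\rangle|\le C_j\omega^{-j}\|f\|_{C^{j+2}}\|u\|_{C^{j+2}}^2 .
\]
\end{lem}

\begin{proof}
Expand \eqref{eq:form} in $h$ and let $D_1$ be the linear part. Both $h$ and $\nabla h$ are $O(\omega^{-1}\|f\|_{C^2})$. Since $e_i$ is trace free and annihilates $\nabla t_i$, the first variation of $R$ obeys the same bound. Up to such an error, the first variation of $Ric$ is
\[
\Xi=3f\sum\eta_i\cos(\omega t_i)e_i .
\]
In \eqref{eq:form} this tensor multiplies only $\nabla u\otimes\nabla\psi$ and $u\psi$, so one integration by parts gains a factor $\omega^{-1}$. This proves the first bound for $D_1$. Every coefficient of $D_1$ carries a factor $e^{\pm\sqrt{-1}\omega t_i}$, and $j$ integrations by parts prove the second bound.

The integrand of \eqref{eq:form} is a quadratic polynomial in the second derivatives of the metric, and its quadratic part comes from $R^2$ and $|Ric|^2$. So, up to coefficients of size $O(\omega^{-1}\|f\|_{C^2}^2)$, the part that is nonlinear in $h$ is $-\frac19\int|\Xi|^2u\psi$. Now $\frac19|\Xi|^2-f^2$ is a sum of terms oscillating with the phases $2\omega t_i$ and $\omega(t_i\pm t_j)$. One integration by parts gives the bound for $D_2$.
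\end{proof}

\section{The limit problem}\label{s:limit}

In this section only, we allow the functional
\[
J(u)=J_g(u)+\tfrac12B(u,u).
\]
Here $B$ belongs to the Banach space of symmetric bilinear forms that are bounded on $W^{2,6}\times W^{2,6/5}$ and on $H^2\times H^2$, and that vanish whenever one argument has compact support in $\cC$. Such forms are unchanged by diffeomorphisms compactly supported in $\cC$.

For a datum $z=(g,\sigma)$ let $\mu$ be the measure $\sigma\,dy$ on $\Sigma$, and consider the equation
\begin{equation}\label{eq:v}
DJ(v)=\mu .
\end{equation}
If $B=0$, it reads $P_gv=v^9+\mu$. Suppose that $v\in W^{2,6}$ is a solution and that $L=D^2J(v)$ is an isomorphism from $W^{2,6}$ to $W^{-2,6}$. Then $v$ extends to a holomorphic function of $(z,B)$, for $z$ in a $C^{10}$ neighborhood. Since $\mu\in W^{-1,6}$, interior regularity shows that near $\Sigma$ this function takes values in $W^{3,6}\subset C^2$. Define the invariant functions
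\[
I(z)=J(v)-\int_T\sigma v,\qquad \cW(z)=-\frac\alpha2\int_T\sigma(y)^2Z(g(y,0))\,dy .
\]
By \eqref{eq:v} and the invariance of $J$ under diffeomorphisms,
\begin{equation}\label{eq:Igrad}
I^1=-v|_\Sigma,\qquad I^2=-\sigma v_t|_\Sigma,\qquad I^3=0,\qquad \cW^1=-\alpha\sigma Z(g).
\end{equation}
The limit problem is the equation
\[
\cR(z):=(I^1,I^2,\cW^3)=0 .
\]
By \eqref{eq:noether}, $\cR$ takes values in the space $\mathcal Y$ of smooth triples whose third component has mean zero. Put
\[
\mathfrak a(\varphi,\psi)=\langle L\varphi,\psi\rangle+\int_T\frac{\sigma}{v_{tt}}\varphi_t\psi_t,\qquad
\mathcal AX=D\cW^3(z)[\Lie_{\chi X}g,\Div(\sigma X)] .
\]
Thus $\mathcal A$ is a second order differential operator on $T$. Let $H^2_\Sigma$ be the space of functions in $H^2(M)$ that vanish on $\Sigma$.

\begin{defn}
A real smooth datum $z$, together with a real form $B$ and a real solution $v$ of \eqref{eq:v}, is a \emph{regular equilibrium} if $\cR(z)=0$ and the following hold.
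\begin{itemize}
\item[(R1)] $\sigma>0$ and $v_{tt}>0$ on $\Sigma$, and $v>0$ on $M\setminus\Sigma$.
\item[(R2)] $P_g+B$ and $L$ are isomorphisms from $W^{2,6}$ to $W^{-2,6}$, and $\mathfrak a$ induces an isomorphism from $H^2_\Sigma$ to its dual.
\item[(R3)] $\mathcal A$ is an isomorphism between the fields of mean zero in $H^2(T)$ and in $L^2(T)$.
\item[(R4)] $\Gamma_{g(x)}(y,0)>Z(g(x))$ for all $x\in\Sigma$ and $y\in\R^4$.
\end{itemize}
\end{defn}

Conditions (R1)--(R4) are open among the solutions of $\cR=0$. For $\zeta=(\sigma,\eta,\xi)\in C^\infty(T;\R\times\R\times\R^4)$ with $\eta$ and $\xi$ small, put
\[
\Psi_\zeta(y,t)=\big(y+\chi(t)\xi(y),\,t+\chi(t)\eta(y)\big),\qquad z(g,\zeta)=(\Psi_\zeta^*g,\sigma).
\]

\begin{prop}\label{prop:persist}
Let $((g_0,\sigma_0),B_0)$ be a regular equilibrium. There is a continuous map $(g,B)\mapsto\zeta(g,B)$, defined near $(g_0,B_0)$ and equal to $(\sigma_0,0,0)$ at that point, such that $(z(g,\zeta(g,B)),B)$ is a regular equilibrium. At $\zeta(g,B)$ the derivative of $\zeta\mapsto\cR(z(g,\zeta))$ has a continuous right inverse $\mathcal V:\mathcal Y\to C^\infty(T;\R^6)$.
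\end{prop}

\begin{proof}
We use the implicit function theorem with quadratic error \cite[Part III, Theorem 3.3.1]{Ham}, which says the following. Let $F(p,\zeta)$ be a smooth tame map of tame Fr\'echet spaces with $F(p_0,\zeta_0)=0$. Suppose that near $(p_0,\zeta_0)$ there are smooth tame maps $\mathcal V(p,\zeta)f$, linear in $f$, and $\mathcal Q(p,\zeta)\{\cdot,\cdot\}$, bilinear, with
\[
D_\zeta F\,\mathcal Vf=f+\mathcal Q\{F,f\}.
\]
Then $F(p,\zeta)=0$ has a smooth tame solution $\zeta(p)$ near $p_0$, with $\zeta(p_0)=\zeta_0$.

We take $p=(g,B)$ and $F=\cR(z(g,\zeta))$. This map is smooth tame by Lemma \ref{lem:equiv}, because pulling back by diffeomorphisms is smooth tame. Write a variation of $\zeta$ as
\begin{equation}\label{eq:dzeta}
\dot\zeta=\big(\varphi+\Div(\sigma X),\ \nu+X\cdot\nabla\eta,\ X+X\cdot\nabla\xi\big).
\end{equation}
The pulled back metric then varies by its Lie derivative along a field that equals $X+\nu\pa_t$ near $\Sigma$. Diffeomorphisms supported in $\cC\setminus\Sigma$ do not affect $\cR$. So $\cR$ varies as it does under the sum of the three variations in \eqref{eq:grad}. Differentiating \eqref{eq:v} and \eqref{eq:Igrad} we find, on $\Sigma$,
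\begin{equation}\label{eq:lin}
\dot I^1=-\dot v+\Big[\frac{\nu I^2}\sigma+X\cdot\nabla I^1\Big],\qquad
\dot I^2=-\sigma(\dot v_t+\nu v_{tt})+\Big[\frac{\varphi I^2}\sigma+\Div(I^2X)\Big],
\end{equation}
where $\dot v$ is defined by
\begin{equation}\label{eq:vdot}
\langle L\dot v,\psi\rangle=\int_T(\varphi\psi+\sigma\nu\psi_t)\quad\text{for all }\psi .
\end{equation}
By duality $L$ is injective on $W^{2,6/5}$, so $\dot v$ is also unique in $H^2$.

Let $f=(f_1,f_2,f_3)\in\mathcal Y$. By (R2) there is a unique $\dot v\in H^2$ with $\dot v=-f_1$ on $\Sigma$ and
\[
\mathfrak a(\dot v,\psi)=-\int_Tf_2\psi_t/v_{tt}\quad\text{for all }\psi\in H^2_\Sigma .
\]
Put $\nu=-(f_2/\sigma+\dot v_t)/v_{tt}$. The functional $\langle L\dot v,\psi\rangle-\int_T\sigma\nu\psi_t$ vanishes on $H^2_\Sigma$, so \eqref{eq:vdot} holds for a unique $\varphi\in H^{-3/2}(T)$. The pair $(\varphi,\nu)$ depends holomorphically and equivariantly on $(z,B,f)$. By Lemma \ref{lem:equiv} it is smooth and is a smooth tame function of these. Next, by (R3), let $X$ be the field of mean zero with
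\[
\mathcal AX=f_3-D\cW^3(z)[\Lie_{\chi\nu\pa_t}g,\varphi],
\]
where $g$ now denotes the metric of $z$. It is smooth tame for the same reason.

Define $\mathcal Vf$ by \eqref{eq:dzeta}. Then $D_\zeta F\,\mathcal Vf-f$ consists of the brackets in \eqref{eq:lin}, which are bilinear in $(F,f)$. So the theorem applies, and $\mathcal V$ is an exact right inverse where $F=0$.
\end{proof}

\begin{prop}\label{prop:base}
Every closed connected five-manifold has a collar $\cC$ and a regular equilibrium with $B=0$.
\end{prop}

\begin{proof}
\textbf{Step 1.} \emph{A compactly supported supersolution.} The four-torus is a hypersurface of $\R^5$, so we may embed $T\times[-t_1,t_1]$ in $M$, with $t_1$ large. Take a metric $g$ on $M$ that is given there by
\[
dt^2+e^{2\beta(t)}(dy_1^2+dy_2^2)+e^{-2\beta(t)}(dy_3^2+dy_4^2).
\]
Here $\beta$ is even, $\beta=0$ for $|t|\le1$, and $\ell:=2\beta'=\sqrt2/t$ for $t\ge2$. Then $R=Ric(\pa_t,\pa_t)=-\ell^2$ and $|Ric|^2=\ell^4+\ell'^2$. For functions of $t$, \eqref{eq:form} gives
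\[
P_g\psi=\psi''''-\tfrac{19}{24}(\ell^2\psi')'+\big(\tfrac1{16}(\ell^2)''-\tfrac{167}{2304}\ell^4-\tfrac19\ell'^2\big)\psi .
\]
For $|t|\ge2$ this becomes
\[
t^4P_g=p(t\pa_t),\qquad p(s)=\big(s(s-3)+\tfrac5{24}\big)^2+\tfrac7{36}\ge c(1+s^4).
\]
Let $\phi(s)=1/(1-s^2)$ on $(-1,1)$, and let
\[
\psi_0=\exp\big(-\va^{-1}\phi(\va\log|t|-2)\big),
\]
extended by zero. Since $|\phi^{(j)}|\le C(1+|\phi'|)^j$, we have
\[
t^4P_g\psi_0=\big[p(-\phi')+O(\va(1+|\phi'|)^4)\big]\psi_0 .
\]
Fix $\va$ small and $t_1>e^{3/\va}$. Then $P_g\psi_0\ge c\psi_0$ on $M$ for some $c>0$. The set $\Omega_0=\{\psi_0>0\}$ meets every component of $M\setminus\Sigma$.

\textbf{Step 2.} \emph{Spreading the supersolution.} Join a given point of $M\setminus\Sigma$ to $\Omega_0$ by an arc. Along the arc choose coordinates $(x_1,x')\in(-2,2)\times\{|x'|<1\}$ in $M\setminus\Sigma$, centered at the point, such that $\{1\le x_1\le3/2\}\Subset\Omega_0$. The function $\phi=1+x_1-4|x'|^2$ has no critical points. So for large $a$, on $\{\phi>0,\ x_1\le1\}$,
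\[
P_ge^{-a/\phi}=\big(a^4\phi^{-8}|\nabla\phi|^4+O(a^3\phi^{-7})\big)e^{-a/\phi}\ge e^{-a/\phi}.
\]
Extend $e^{-a/\phi}$ by zero, cut it off in $1\le x_1\le3/2$, and add a large multiple of $\psi_0$. Summing finitely many such functions we obtain a smooth $\psi\ge0$ that vanishes near $\Sigma$, is positive outside $\{|t|<1/2\}$, and satisfies $P_g\psi\ge c\psi$ on $M$.

\textbf{Step 3.} \emph{A solution with a potential.} For a new small $\va$, let $w$ solve $w''''=w^9$ on $[0,1]$ with $w=w'=0$ and $w''=w'''=\va$ at $0$. Then $w>0$ on $(0,1]$ and $w=O(\va)$ in $C^4$. Let $\chi_2$ be a cutoff equal to $1$ for $|t|\le1/2$ and supported in $|t|<1$, and put
\[
v=\chi_2\,w(|t|)+a\va\psi,\qquad\sigma=2\va .
\]
The function $P_gv-v^9-\mu$ vanishes near $\Sigma$. It is at least $a\va\psi(c-C(a\va)^8)$ for $|t|\le1/2$, and at least $ca\va\psi-C\va-C(a\va)^9$ elsewhere. Take $a$ large and then $\va$ small. We obtain
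\begin{equation}\label{eq:model}
(P_g-V)v=v^9+\mu,\qquad V\ge0\text{ smooth},\qquad V=0\text{ near }\Sigma ,
\end{equation}
and (R1) holds.

\textbf{Step 4.} \emph{Nondegeneracy.} For $0<s<1$ the function $sv$ solves the equation in \eqref{eq:model} with $s\sigma$ and $V_s=V+(1-s^8)v^8$. Let $B$ be the form of the potential $-V_s$. The three forms in (R2) are symmetric and Fredholm. Each depends on $s$ only through a nonzero multiple of $s^8\int v^8\varphi\psi$. For each form the kernels belonging to different $s$ are orthogonal in $L^2(v^8\dv_g)$. So for all but countably many $s$ all three forms are nondegenerate. Fix such an $s$.

We now restore the vanishing of the potential near $\Sigma$. Let $\psi=0$ for $|t|\le t_2<1/2$. There $V_s$ is an even function of $t$, positive for $t\ne0$. Multiply it by an even cutoff that vanishes for $|t|\le\va_1$ and equals $1$ for $|t|\ge2\va_1$. Solve the ordinary differential equation with this potential on $[0,t_2]$, with the Cauchy data of $sv$ at $0$, and reflect evenly. Patch the result to $sv$ in $t_2/2\le|t|\le t_2$, and there define the potential by the equation.

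As $\va_1\to0$, the new function converges to $sv$ in $C^4([0,t_2])$, and the new potential converges uniformly to $V_s$. For small $\va_1$ this potential is nonnegative. Thus we may assume \eqref{eq:model}, (R1) and (R2), with $B=B_0$ the form of $-V$. Choose $t_0$ so small that $g$ is flat and $V=0$ near the closure of $\cC$.

\textbf{Step 5.} \emph{The lattice conditions.} Condition (R4) is Lemma \ref{lem:D4}(i). Since the datum is translation invariant on $\cC$, $\cW^3$ is constant, hence zero by \eqref{eq:noether}. Thus $\cR=0$, and $\mathcal A$ is the Hessian at $X=0$ of
\[
-\frac\alpha2\sigma^2\int_T(\det F)^2Z(F^TF),\qquad F=1+\nabla X .
\]
To find its symbol take $F=1+b\otimes e$ with $|e|=1$. The averages over $y\in\mathbb S^3$ of $(b\cdot y)(e\cdot y)$ and of its square are $b\cdot e/4$ and $(|b|^2+2(b\cdot e)^2)/24$. So the average of $|Fy|^{-1}$ is
\[
1-\tfrac14b\cdot e-\tfrac1{16}|b|^2+\tfrac18(b\cdot e)^2+O(|b|^3).
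\]
Also $\det F=1+b\cdot e$. By Lemma \ref{lem:D4}(ii), the quadratic part of $(\det F)^2Z(F^TF)$ is
\[
\tfrac1{16}Z(1)\big(10(b\cdot e)^2-|b|^2\big).
\]
Hence $\mathcal A$ is a nonzero multiple of $\Delta-10\nabla\Div$, whose symbol is invertible. This proves (R3), so $((g,\sigma),B_0)$ is a regular equilibrium.

\textbf{Step 6.} \emph{Removing the potential.} Choose a smooth $f$ that vanishes on $\cC$, with $f^2$ uniformly close to $V$. For large $\omega$, Lemma \ref{lem:ripple} shows that the form $B$ of $P_{g[f,\omega]}-P_g$ is close to $B_0$. Proposition \ref{prop:persist} gives a regular equilibrium $(z(g,\zeta),B)$. Its functional $J$ is that of the metric $\Psi_\zeta^*(g[f,\omega])$, which agrees with $\Psi_\zeta^*g$ on $\cC$. This metric therefore gives a regular equilibrium with $B=0$.
\end{proof}

\section{Expansions for a lattice of bubbles}\label{s:lattice}

Fix a regular equilibrium $z_0=(g_0,\sigma_0)$ with $B=0$. In this section $z=(g,\sigma)$ ranges over a small complex ball about $z_0$ in $C^{20}$, and $v$ is the corresponding solution of $P_gv=v^9+\mu$. Let $N$ be large, $d=1/N$ and $\tau\in T$. The radius of the ball and all constants are independent of $z$, $N$ and $\tau$.

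The \emph{sites} are the $N^4$ points $x_k=(y_k,0)$, where $y_k=\tau+dk$ and $k\in\Lambda/N\Lambda$. Write $\sigma_k=\sigma(y_k)$, $g_k=g(x_k)$ and
\[
a_k=d^4\sigma_k,\qquad\lambda_k=105^{-1/4}(\alpha a_k)^2,\qquad
U_k(x)=\frac{\alpha a_k}{(\lambda_k^2+|x-x_k|_{g_k}^2)^{1/2}} .
\]
For the constant metric $g_k$ on $\R^5$ we have $\Delta^2U_k=U_k^9$ and $\int U_k^9=a_k$, while $S=\int U_k^{10}$ is a universal positive constant. For complex data these identities hold by analytic continuation. The scale $\lambda_k$ is comparable to $d^8$.

Let $r(x)$ be the distance from $x$ to the set of sites, and put
\[
b=\frac{d^4}{d^8+r},\qquad\varpi=d^{7/2}+d^2b^{1/2},\qquad\|w\|_*=\sup_M\frac{|w|}{\varpi}.
\]
Note that $\varpi\le2$. Let $\cK\varphi(x)=\int_M\varphi(x')\,\mathrm{dist}(x,x')^{-1}dx'$. Integrating separately over the cell of the site nearest to $x$, over the other cells of the layer $|t|\le d$, and over the rest of $M$, we get
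\begin{equation}\label{eq:conv}
\cK b\le Cd^4|\log d|,\quad\cK b^7\le Cd^8(1+b),\quad\cK b^8\le Cd^4(1+b),\quad\cK\varpi\le Cd^{7/2},
\end{equation}
and $\int_M(b+b^8)\le Cd^4|\log d|$.

Let $\chi_k$ be a radial cutoff at scale $d$, equal to $1$ for $|x-x_k|\le d/8$ and supported in $|x-x_k|<d/4$. Our first approximation is
\[
A=v+\Phi,\qquad\Phi=G(f-\mu),\qquad f=\sum_kf_k,\qquad f_k=\chi_kU_k^9 .
\]
It satisfies $P_gA=v^9+f$.

\begin{lem}\label{lem:Phi}
We have $|\Phi|\le Cb$ on $M$. If $|t|\le d$ and $x_k$ is a site nearest to $x=(y,t)$ in the coordinates of the collar, then
\begin{equation}\label{eq:Phi}
\Phi(x)=U_k(x)+d^3\alpha\sigma_k\,\Gamma^*_{g_k}\Big(\frac{x-x_k}d\Big)+O(d^{7/2}).
\end{equation}
\end{lem}

\begin{proof}
If $|x-x_j|\ge d/2$, then \eqref{eq:green} gives $Gf_j(x)=a_jG(x,x_j)+O(d^{12}|x-x_j|^{-2})$. The sum of these errors is $O(d^8)$. Put $\varphi(y')=\sigma(y')G(x,(y',0))$. Outside the layer $|t|\le d$, \eqref{eq:poisson} applied to $\varphi$ gives $|\Phi|\le Cd^5r^{-2}+Cd^8\le Cb$.

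Now let $|t|\le d$. By \eqref{eq:green} and the integral equation for $U_k$,
\[
Gf_k(x)=U_k(x)+O\big(d^4(d^8)^{-1/16}\big)=U_k(x)+O(d^{7/2}).
\]
It remains to evaluate $d^4\sum_{j\ne k}\varphi(y_j)-\int\varphi$. Let $\rho=|x-(y',0)|$. By \eqref{eq:green}, $\varphi=\varphi_1+\varphi_2$, where $\varphi_1$ is $\alpha\sigma(y)|x-(y',0)|_{g(x)}^{-1}$ times a cutoff of fixed size, and $|\nabla^i\varphi_2|\le C\rho^{-i-1/16}$ for $i\le5$. By scaling, the contribution of $\varphi_1$ is
\[
d^3\alpha\sigma(y)\Gamma^*_{g(x)}((x-x_k)/d)+O(d^5).
\]
Replacing $\sigma(y)$ and $g(x)$ by $\sigma_k$ and $g_k$ costs $O(d^4)$. Split $\varphi_2$ by a cutoff at a large fixed multiple of $d$. The outer part contributes $O(d^{4-1/16})$ by \eqref{eq:poisson}. For the inner part, the sum and the integral are each $O(d^{4-1/16})$. This proves \eqref{eq:Phi}. It implies $|\Phi|\le Cb$ in the layer, where $b\ge cd^3$.
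\end{proof}

Define
\[
U_{k,0}=\frac{\pa U_k}{\pa\sigma_k},\qquad U_{k,l}=-d^8\pa_lU_k\quad(1\le l\le5),\qquad Y_{k,l}=d^4\chi_kU_k^8U_{k,l}.
\]
Then $|Y_{k,l}|\le Cb^8$, $\int|Y_{k,l}|\le Cd^8$ and $\int|\nabla Y_{k,l}|\le C$.

\begin{prop}\label{prop:LS}
For large $N$ there are a function $w$ and numbers $c_{k,l}$, with $\|w\|_*+\max|c_{k,l}|\le C$, such that $u=A+w$ satisfies
\begin{equation}\label{eq:LS}
P_gu=u^9+\sum_{k,l}c_{k,l}Y_{k,l},\qquad\int_MY_{k,l}\,w\dv_g=0 .
\end{equation}
They are unique under this bound, also with $2C$ in place of $C$. They are holomorphic in $z$, continuous in $\tau$, and real for real $z$.
\end{prop}

\begin{proof}
Consider the linear map
\[
\mathcal T(w,c)=\Big(w-G\big(9A^8w+\textstyle\sum c_{k,l}Y_{k,l}\big),\ \big(d^{-8}\int Y_{k,l}w\big)_{k,l}\Big),
\]
with the norm $\|w\|_*+\max|c_{k,l}|$ on both sides. It is Fredholm of index zero and holomorphic in $z$. By \eqref{eq:conv} it is uniformly bounded. We claim that it has a uniformly bounded inverse. By Cauchy's inequalities, after shrinking the ball, it suffices to prove the a priori estimate at $z=z_0$.

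Suppose that, along a sequence $N\to\infty$, $(w,c)$ has norm one and $\mathcal T(w,c)\to0$. Since $|A^8-v^8|\le C(b+b^8)$, \eqref{eq:conv} gives
\[
|w-G(9v^8w)|\le o(1)\varpi+Cd^4b .
\]
The operator $1-9Gv^8$ is invertible on $C^0(M)$ by (R2). Its inverse is $1+(1-9Gv^8)^{-1}9Gv^8$. Using \eqref{eq:conv} again we obtain $|w|\le o(1)\varpi+Cd^4b$. The ratio $d^4b/\varpi$ is small when $r/d^8$ is large. So there are a constant $\rho$ and sites $x_k$ for which
\[
\sup_{|x-x_k|\le\rho d^8}|w|+\max_l|c_{k,l}|
\]
stays away from zero.

Rescale by $d^8$ about $x_k$ and make a linear change of variables so that $g_k$ becomes Euclidean. The first component of $\mathcal T(w,c)$ tends to zero uniformly. By \eqref{eq:green} and \eqref{eq:conv}, so do the contributions to the potential from $r\ge d/8$, from the other sites, and from $A^8-U_k^8$, on compact sets in the new variable. The remaining potential is equicontinuous up to $o(1)$. Hence a subsequence converges locally uniformly to a nonzero pair $(w_\infty,c)$, with $w_\infty$ bounded and
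\[
w_\infty=\alpha|x|^{-1}*\Big(9U^8w_\infty+\sum_lc_lU^8U_{,l}\Big),\qquad\int_{\R^5}U^8U_{,l}\,w_\infty=0 .
\]
Here $U$ is a standard bubble, and $U_{,0},\dots,U_{,5}$ form a basis of its derivatives with respect to scale and center. These six functions span the bounded solutions of $\psi=\alpha|x|^{-1}*(9U^8\psi)$; see \cite{LW} and \cite[Lemma 5.1]{LX}. Pairing the equation with $U^8U_{,l}$ gives $c=0$. Then $w_\infty$ is a combination of the $U_{,l}$, and it vanishes by orthogonality. This contradiction proves the claim.

Put $E=A^9-v^9-f$. Lemma \ref{lem:Phi} gives $|E|\le C(b+b^8)$, so $\|GE\|_*\le C$. The system \eqref{eq:LS} is
\[
\mathcal T(w,c)=\big(GE+G\mathcal N(w),0\big),\qquad\mathcal N(w)=(A+w)^9-A^9-9A^8w .
\]
We have $(1+b)^7\varpi^2\le C(d^7+d^4b+b^7)$. By \eqref{eq:conv}, $G\mathcal N$ has Lipschitz constant $O(d^{7/2})$ on each bounded set for $\|\cdot\|_*$. The contraction principle finishes the proof.
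\end{proof}

\begin{prop}\label{prop:energy}
The function $u$ of Proposition \ref{prop:LS} satisfies
\[
J_g(u)=\tfrac25SN^4+I(z)+d^3\cW(z)+O(d^{7/2}).
\]
\end{prop}

\begin{proof}
We have $DJ_g(A)=-E$ and $|P_gw|\le C(b+b^8+\varpi)$. Hence
\[
|J_g(u)-J_g(A)|\le C\int_M(b+b^8+\varpi^2)\le Cd^4|\log d| .
\]
From $P_gv=v^9+\mu$ and $P_g\Phi=f-\mu$ we get
\[
J_g(A)=J_g(v)+\tfrac12\langle f+\mu,\Phi\rangle-\int_M\Big(\tfrac1{10}\Phi^{10}+v\Phi^9+O(b^2+b^8)\Big).
\]
The functions $v$ and $G\mu$ are uniformly Lipschitz. Their restrictions to $\Sigma$ are bounded in $C^5$, by the proof of Lemma \ref{lem:equiv} with $m=10$ and with $C^0(T)$ as target. So \eqref{eq:poisson} gives $\langle\mu,\Phi\rangle=\langle f-\mu,G\mu\rangle=O(d^5)$.

Put $\beta_k=d^3\alpha\sigma_kZ(g_k)$. On the support of $\chi_k$, \eqref{eq:Phi} gives $\Phi=U_k+\beta_k+O(d^2r+d^{7/2})$. Moreover
\[
\int\chi_kU_k^{10}\dv_g=S+O(d^8),\qquad\int f_k\dv_g=a_k+O(d^{12}),\qquad\int r|f_k|=O(d^{12}).
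\]
Since $b\le Cd^3$ where no $\chi_k$ equals one, it follows that
\begin{align*}
\tfrac12\langle f,\Phi\rangle&=\sum_k\big(\tfrac12S+\tfrac12a_k\beta_k\big)+O(d^{7/2}),\\
\int_M\big(\tfrac1{10}\Phi^{10}+v\Phi^9\big)&=\sum_k\big(\tfrac1{10}S+a_k\beta_k+a_kv(x_k)\big)+O(d^{7/2}).
\end{align*}
Finally $\sum a_kv(x_k)=\int_T\sigma v+O(d^5)$ and $-\frac12\sum a_k\beta_k=d^3\cW(z)+O(d^4)$.
\end{proof}

\section{Positive approximate solutions of arbitrary order}\label{s:approx}

Apply Proposition \ref{prop:persist} at $z_0$, with $B=0$, and write $\zeta(g)$ for the resulting map. Let $\cU$ be an open neighborhood of $g_0$ on which it is defined. We take $\cU$ so small that $z(g,\zeta(g))$ lies in the interior of the balls on which Lemma \ref{lem:equiv} is applied below.

For $g\in\cU$, let $\Sigma_g$, $m_g$ and $v_g$ be the images under $\Psi_{\zeta(g)}$ of $\Sigma$, of the measure $dy$, and of the function $v$ belonging to $z(g,\zeta(g))$. They depend continuously on $g$ and have the properties listed in the first part of Theorem \ref{thm:2}.

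\begin{prop}\label{prop:approx}
Let $g\in\cU$ and $K>0$. For large $N$ there are $u_N\in C^\infty(M)$ such that, for every $j\ge0$,
\begin{equation}\label{eq:approx}
u_N\ge cd^3,\qquad\|u_N\|_{C^j}\le C_jd^{-4-8j},\qquad\|P_gu_N-u_N^9\|_{C^j}\le C_jd^{K-8j},
\end{equation}
with $c>0$ and $C_j$ independent of $N$. As $N\to\infty$, $u_N\to v_g$ in $L^1(M)$ and locally uniformly on $M\setminus\Sigma_g$, and $N^{-4}u_N^{10}\dv_g\rightharpoonup S\,m_g$.
\end{prop}

\begin{proof}
\textbf{Step 1.} \emph{Almost critical points of the averaged energy.} Denote the function of Proposition \ref{prop:LS} by $u_{z,\tau}$ and its energy by $\mathcal E(z,\tau)$. Put
\[
F_N(z)=\int_T\mathcal E(z,\tau)\,d\tau-\tfrac25SN^4 .
\]
Consider a diffeomorphism close to the identity that is a translation for $|t|\le t_0$. By uniqueness in Proposition \ref{prop:LS}, pulling back by it carries solutions of \eqref{eq:LS} to solutions, and only shifts $\tau$. So $F_N$ is invariant. By Proposition \ref{prop:energy},
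\begin{equation}\label{eq:FN}
F_N=I+d^3\cW+d^{7/2}H_N ,
\end{equation}
where $H_N$ is invariant, holomorphic and bounded independently of $N$.

Put $\cR_N(\zeta)=(F_N^1,F_N^2,d^{-3}F_N^3)(z(g,\zeta))$. It belongs to $\mathcal Y$ by \eqref{eq:noether}. Since $I^3=0$,
\[
\cR_N(\zeta)=\cR(z(g,\zeta))+d^{1/2}\mathcal S_N(\zeta).
\]
By Lemma \ref{lem:equiv}, $\mathcal S_N$ and its derivative satisfy tame estimates near $\zeta(g)$, uniformly in $N$. Let $\mathcal V$ be the right inverse at $\zeta(g)$ from Proposition \ref{prop:persist}, and define
\[
\zeta_1=\zeta(g),\qquad\zeta_{i+1}=\zeta_i-\mathcal V\cR_N(\zeta_i).
\]
We claim that, for each fixed $i$ and in every $C^j$ norm,
\[
\zeta_i-\zeta(g)=O(d^{1/2}),\qquad\cR_N(\zeta_i)=O(d^{i/2}).
\]
This is clear for $i=1$. Suppose it holds for $i$. On the segment from $\zeta_i$ to $\zeta_{i+1}$, the operator $1-D\cR_N\,\mathcal V$ maps bounded subsets of $\mathcal Y$ to sets of size $O(d^{1/2})$ in every $C^j$. Integrating along the segment gives the claim for $i+1$.

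Let $K'$ be a large integer, $\zeta=\zeta_{2K'}$ and $z=z(g,\zeta)=(\tilde g,\sigma)$. Then $z\to z(g,\zeta(g))$ in $C^\infty$, and
\begin{equation}\label{eq:crit}
F_N^1(z),\ F_N^2(z),\ F_N^3(z)=O(d^{K'}).
\end{equation}

\textbf{Step 2.} \emph{The multipliers are small.} For $y\in T$ let $c(y)\in\R^6$ be the multiplier in \eqref{eq:LS} at the site $(y,0)$ of the lattice through $y$. As a function of the datum, $c$ is bounded, holomorphic and equivariant. By Lemma \ref{lem:equiv} it is bounded in $C^\infty(T)$, uniformly in $N$.

Let $\varphi=(\varphi_0,\dots,\varphi_5)\in C^\infty(T;\R^6)$ and $\mathbf V=d^8\chi(t)\sum_{l\ge1}\varphi_l\pa_l$. A dot will denote the derivative in the direction $(\Lie_{\mathbf V}\tilde g,\varphi_0)$. By \eqref{eq:LS} and the invariance of $J$ under diffeomorphisms,
\[
\dot{\mathcal E}=\sum_{k,l}c_{k,l}\int_MY_{k,l}\,(\dot u-\mathbf V\cdot\nabla u)\dv_{\tilde g}.
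\]
On the support of $\chi_k$ the function $u-U_k$ is bounded and holomorphic in $z$. So its dot derivative is $O(\|\varphi\|_{C^{21}})$ by Cauchy's inequalities. In the term with $\mathbf V\cdot\nabla(u-U_k)$ we integrate by parts. Also
\[
\dot U_k-\mathbf V\cdot\nabla U_k=\sum_{l'}\varphi_{l'}(y_k)U_{k,l'}+O(d^4\|\varphi\|_{C^1}).
\]
Hence each integral equals
\[
d^4\sum_{l'}\mathsf M_{ll'}(y_k)\varphi_{l'}(y_k)+O(d^8\|\varphi\|_{C^{21}}),\qquad
\mathsf M_{ll'}(y_k)=\int\chi_kU_k^8U_{k,l}U_{k,l'}\dv_{\tilde g}.
\]
The matrices $\mathsf M$ are uniformly positive definite. Integrating in $\tau$ gives
\[
\dot F_N=\int_Tc\cdot\mathsf M\varphi+O(d^4\|c\|_{L^2}\|\varphi\|_{C^{21}}).
\]
Take $\varphi=c$. The left side is $O(d^{K'})$ by \eqref{eq:crit}. Since $c$ is bounded in $C^\infty$, interpolation gives $\|c\|_{C^{21}}\le C_\theta\|c\|_{L^2}^{1-\theta}$ for every $\theta\in(0,1)$. Thus
\[
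\|c\|_{L^2}^2\le Cd^{K'}+C_\theta d^4\|c\|_{L^2}^{2-\theta}.
\]
With $\theta=8/K'$ we get $\|c\|_{L^2}\le Cd^{K'/2}$, and then $\sup|c|\le Cd^{K'/4}$.

Let $u=u_{z,0}$. Since $|u|\le Cd^{-4}$, elliptic estimates for \eqref{eq:LS} on balls of radius $d^8$ give $\|u\|_{C^j}\le C_jd^{-4-8j}$. Also $\|Y_{k,l}\|_{C^j}\le C_jd^{-32-8j}$. So the last two estimates in \eqref{eq:approx} hold for $u$ and $\tilde g$ if $K'\ge4(K+32)$.

\textbf{Step 3.} \emph{Positivity.} By \eqref{eq:Igrad}, \eqref{eq:FN} and \eqref{eq:crit},
\[
v=-d^3\alpha\sigma Z(\tilde g)+O(d^{7/2}),\qquad v_t=O(d^3)\quad\text{on }\Sigma .
\]
By (R1), $v$ is bounded below by a positive constant outside a fixed neighborhood of $\Sigma$. In that neighborhood
\[
v(y,t)\ge-d^3\alpha\sigma(y)Z(\tilde g(y,0))+ct^2-Cd^{7/2}.
\]
Moreover $|w|\le C\varpi\le C(d^{7/2}+d^{1/2}b)$.

Outside the layer $|t|\le d^{5/4}$ we have $v\ge cd^{5/2}$ and $|\Phi|+|w|\le Cd^{11/4}$, so $u\ge cd^{5/2}$. Inside this layer let $x_k$ be the nearest site and $\hat x=(x-x_k)/d$. By \eqref{eq:Phi},
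\[
\frac{u(x)}{d^3\alpha\sigma_k}\ge\frac{1-Cd^{1/2}}{(\lambda_k^2d^{-2}+|\hat x|_{\tilde g_k}^2)^{1/2}}+\Gamma^*_{\tilde g_k}(\hat x)-Z(\tilde g_k)-Cd^{1/2}.
\]
The right side exceeds $1$ if $|\hat x|$ is less than a small fixed number. Otherwise it equals $\Gamma_{\tilde g_k}(\hat x)-Z(\tilde g_k)+o(1)$. The last coordinate of $\hat x$ is $O(d^{1/4})$, so by (R4) and compactness this is bounded below by a positive constant. Hence $u\ge cd^3$ on $M$.

Put $u_N=u\circ\Psi_\zeta^{-1}$. Then \eqref{eq:approx} holds. The convergence to $v_g$ follows from $|u-v|\le C(b+d^{7/2})$. The convergence of the measures follows because $u-\sum\chi_kU_k$ is bounded and the sites become equidistributed in $T$.
\end{proof}

\section{Exact solutions and proofs of the theorems}\label{s:final}

\begin{prop}\label{prop:exact}
Let $g\in\cU$ and $m\ge4$. For large $K$ the functions $u_N$ of Proposition \ref{prop:approx} have the following property. For large $N$ there are smooth metrics $g_N$ and nondegenerate positive solutions $\tilde u_N$ of $P_{g_N}\tilde u_N=\tilde u_N^9$ such that $g_N\to g$ in $C^m$ and $\sup|\tilde u_N-u_N|\le d^4$.
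\end{prop}

\begin{proof}
Put $u=u_N$, $\omega=d^{-K_1}$ and $\delta=d^{K_2}$. The numbers $K_1$, $K_2$, $K$ are large and are chosen in this order. The letter $\kappa$ denotes positive exponents that may change from line to line but do not depend on $K_1$, $K_2$ or $K$. A family of functions is \emph{tempered} if, for one such $\kappa$, its $C^j$ norms are $O(d^{-\kappa(j+1)})$ for all $j$. By \eqref{eq:approx}, $u$ and $1/u$ are tempered.

Let $\cH$ be the span of the eigenfunctions of $-\Delta_g$ with eigenvalues at most $d^{-17}$, with the $L^2$ norm. Then $\dim\cH\le Cd^{-43}$, and the unit vectors of $\cH$ are tempered. For potentials with $|V|\le Cd^{-32}$, the operator $P_g-V$ is uniformly $H^2$ coercive on $\cH^\perp$.

\textbf{Step 1.} \emph{A potential for which the solution is exact and nondegenerate.} For $s\in[\delta^2,2\delta^2]$ put
\[
\bar u=(1-s)u,\qquad V=\frac{P_gu}u-\bar u^8 .
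\]
Then $(P_g-V)\bar u=\bar u^9$, and the linearized operator is
\[
L_s=P_g-V-9\bar u^8=P_g-\frac{P_gu}u-8(1-s)^8u^8 .
\]
By coercivity on $\cH^\perp$, the operator $P_g-P_gu/u$ has at most $\dim\cH$ eigenvalues below $9$ with respect to the weight $u^8$. So we can fix $s$ such that $8(1-s)^8$ is at distance at least $\delta^2d^{44}$ from all eigenvalues. Then
\begin{equation}\label{eq:gap}
\|L_s^{-1}\|_{L^2\to L^2}\le\delta^{-2}d^{-\kappa}.
\end{equation}
We have $V=(1-(1-s)^8)u^8+(P_gu-u^9)/u$. For large $K$, the function $\delta^{-2}V$ is therefore tempered and at least $cd^{24}$.

\textbf{Step 2.} \emph{Metrics that imitate the potential.} For real $e'\in\cH$ with $\|e'\|\le\omega^{-1/2}$ put
\[
f=(V+\delta^2e'/\bar u)^{1/2},\qquad g'=g[f,\omega].
\]
For large $K_1$, $f/\delta$ is positive and tempered. By Lemma \ref{lem:ripple},
\[
P_{g'}=P_g-V+D,\qquad D=D_1+D_2-\delta^2e'/\bar u,
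\]
and, since $\delta\le\omega^{-1}$,
\begin{equation}\label{eq:D}
\|D\|_{H^2\to H^{-2}}\le\delta\omega^{-1}d^{-\kappa}.
\end{equation}
The definition of $g'$ also gives $\|D\|_{H^4\to L^2}\le\delta\omega^2d^{-\kappa}$ and $\|g'-g\|_{C^m}\le\delta\omega^md^{-\kappa(m+1)}$. By the choice of $K_2$ these can be made smaller than any prescribed power of $d$.

\textbf{Step 3.} \emph{Reduction to $\cH$.} Put
\[
J_0(\psi)=J_g(\psi)-\tfrac12\int V\psi^2,\qquad J_1(\psi)=J_{g'}(\psi)=J_0(\psi)+\tfrac12\langle D\psi,\psi\rangle .
\]
The space $H^4(M)$ is an algebra. The projection of $L_s$ to $\cH^\perp$ has an inverse from $L^2$ to $H^4$ of norm at most $d^{-\kappa}$. So the contraction principle in $H^4$ applies for $e$ in a complex ball of radius $d^\kappa$ in $\cH\otimes\mathbb C$. For $i=0,1$ it gives a unique $\psi_i(e)\in\bar u+e+\cH^\perp$ near $\bar u$ at which $DJ_i$ vanishes on $\cH^\perp$. These functions are holomorphic in $e$, and $\psi_0(0)=\bar u$.

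The function $\psi_0(e)$ solves $(P_g-V)\psi_0-\psi_0^9\in\cH\otimes\mathbb C$, with a right side of norm at most $d^{-\kappa}$. By elliptic estimates on balls of radius $d^\kappa$ it is tempered. Subtracting the equations of $\psi_0$ and $\psi_1$ and using the two bounds for $D$, we get
\[
\|\psi_1-\psi_0\|_{H^4}\le\delta\omega^2d^{-\kappa},\qquad\|\psi_1-\psi_0\|_{H^2}\le\delta\omega^{-1}d^{-\kappa}.
\]
Put $\mathcal F_i(e)=J_i(\psi_i(e))$. Since $DJ_0(\psi_0)$ annihilates $\psi_1-\psi_0$, \eqref{eq:D} gives
\[
\mathcal F_1-\mathcal F_0=\tfrac12\langle D\psi_0,\psi_0\rangle+O(\delta^2\omega^{-2}d^{-\kappa}).
\]
Since $f$ and $\psi_0$ are tempered and $K_1$ is large, Lemma \ref{lem:ripple} shows that $\langle D_1\psi_0,\psi_0\rangle$ is smaller than every power of $d$. With the bound for $D_2$ this yields
\begin{equation}\label{eq:F10}
\mathcal F_1(e)-\mathcal F_0(e)=-\frac{\delta^2}2\int_M\frac{e'}{\bar u}\psi_0(e)^2+O(\delta^2\omega^{-1}d^{-\kappa}).
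\end{equation}
By Cauchy's inequalities, \eqref{eq:F10} may be differentiated twice at $e=0$.

\textbf{Step 4.} \emph{Choice of the metric.} We have $\nabla\mathcal F_0(0)=0$ and $\psi_0(0)=\bar u$, and $D\psi_0(0)$ differs from the identity by a map into $\cH^\perp$. So \eqref{eq:F10} gives
\[
\nabla\mathcal F_1(0)=-\delta^2e'+O(\delta^2\omega^{-1}d^{-\kappa}).
\]
For large $K_1$, the continuous map $e'\mapsto e'+\delta^{-2}\nabla\mathcal F_1(0)$ sends the ball $\|e'\|\le\omega^{-1/2}$ into itself. Brouwer's theorem gives $e'$ with $\nabla\mathcal F_1(0)=0$, and then $\|e'\|\le\omega^{-1}d^{-\kappa}$. For this $e'$, \eqref{eq:F10} gives
\[
\nabla^2\mathcal F_1(0)=\nabla^2\mathcal F_0(0)+O(\delta^2\omega^{-1}d^{-\kappa}).
\]
The inverse of $\nabla^2\mathcal F_0(0)$ is the compression of $L_s^{-1}$ to $\cH$. By \eqref{eq:gap}, $\nabla^2\mathcal F_1(0)$ is invertible for large $K_1$.

Thus $\tilde u_N=\psi_1(0)$ is a nondegenerate critical point of $J_{g'}$, and it is smooth by elliptic regularity. We have $\sup|\tilde u_N-u|\le\delta\omega^2d^{-\kappa}\le d^4$, so $\tilde u_N>0$ by \eqref{eq:approx}. Take $g_N=g'$.
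\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:1} and \ref{thm:2} and of Corollary \ref{cor:local}]
Fix a distance on $M$, and a distance on the probability measures on $M$ that induces weak convergence. For $i\ge1$ let $\mathcal O_i$ be the set of $g\in\cU$ for which \eqref{eq:main} has a nondegenerate solution $u$ with the following properties:
\begin{itemize}
\item the volume of $u^4g$ is greater than $i$;
\item the normalized volume measure of $u^4g$ is at distance less than $1/i$ from $m_g$;
\item $\|u-v_g\|_{L^1}<1/i$, and $|u-v_g|<1/i$ wherever $\mathrm{dist}(\cdot,\Sigma_g)\ge1/i$.
\end{itemize}
A nondegenerate positive solution persists under small changes of the metric, and $\Sigma_g$, $m_g$, $v_g$ are continuous in $g$. So $\mathcal O_i$ is open.

Every neighborhood of a metric $g\in\cU$ contains, for some $m$, all smooth metrics in a $C^m$ ball about $g$. Take the neighborhood so small that $\Sigma_g$, $m_g$ and $v_g$ vary on it by much less than $1/i$. By Propositions \ref{prop:approx} and \ref{prop:exact}, the metrics $g_N$ lie in this neighborhood and in $\mathcal O_i$ for large $N$. So $\mathcal O_i$ is dense in $\cU$.

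By Baire's theorem, $\mathcal G=\bigcap_i\mathcal O_i$ is a dense $G_\delta$ subset of $\cU$. This proves both theorems. If $g\in\mathcal G$ and $\Omega$ is a ball centered on $\Sigma_g$, then $m_g(\Omega)>0$, so $\int_\Omega u_i^{10}\to\infty$. The embedding $H^2(\Omega)\subset L^{10}(\Omega)$ gives the corollary.
\end{proof}

\appendix
\section{The Epstein zeta function of $D_4$}

\begin{proof}[Proof of Lemma \ref{lem:D4}]
(i) The assertion is invariant under scaling, so we work with $D_4$, which has covolume $2$. Put
\[
\Theta(y,s)=\sum_{k\in D_4}e^{-s|y-k|^2}=\bar\Theta(s)\sum_{q\in D_4^*}e^{-\pi^2|q|^2/s}\cos(2\pi q\cdot y),\qquad\bar\Theta(s)=\frac{\pi^2}{2s^2}.
\]
We use $|y|^{-1}=\pi^{-1/2}\int_0^\infty s^{-1/2}e^{-s|y|^2}ds$. The part $s<\va$ of this integral has fifth derivatives of $L^1$ norm $O(\va)$, so by \eqref{eq:poisson} we may sum under the integral sign. Up to a common positive factor,
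\[
\Gamma_1(y,0)=\int_0^\infty\big(\Theta(y,s)-\bar\Theta(s)\big)\frac{ds}{\sqrt s},\qquad
Z(1)=\int_0^\infty\big(\Theta(0,s)-1-\bar\Theta(s)\big)\frac{ds}{\sqrt s}.
\]
We must show that $\int_0^\infty h(s)s^{-1/2}ds>0$, where $h(s)=1+\Theta(y,s)-\Theta(0,s)$.

The number of vectors of $D_4$ with $|k|^2=2j$ is $24$ times the sum of the odd divisors of $j$. Hence
\[
\Theta(0,2)=1+24e^{-4}+24e^{-8}+96e^{-12}+\dots<1.45,\qquad\bar\Theta(2)>1.23 .
\]
The Fourier series gives $h\ge1-2(\Theta(0,s)-\bar\Theta(s))$. Nonzero vectors of $D_4^*$ have length at least one, so each term of the series for $\Theta(0,s)-\bar\Theta(s)$ is increasing for $s\le2$. Therefore $h\ge1/2$ on $(0,2]$. For $s\ge2$ we have $h\ge1-\Theta(0,s)\ge-\frac12e^{-2(s-2)}$. The integral is thus at least $\sqrt2-1/(4\sqrt2)>0$. Since $\Gamma_1(\cdot,0)$ has mean zero, it follows that $Z(1)<0$.

(ii) The number $Z(\gamma)$ is the value at $|y|_\gamma^{-1}$ of a linear functional on the smooth functions on $\R^4\setminus\{0\}$ that are homogeneous of degree $-1$. This functional is the regularized sum over $\Lambda\setminus\{0\}$ minus the integral. It is invariant under the automorphism group of $D_4$, which is the Weyl group of $F_4$. The basic invariants of that group have degrees $2$, $6$, $8$ and $12$. So the average of a quartic form over the group is $|y|^4$ times its average over $\mathbb S^3$. The Taylor polynomial of degree two of $|y|_\gamma^{-1}$ at $\gamma=1$ is $|y|^{-5}$ times a quartic form in $y$. This proves (ii).
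\end{proof}

\end{document}
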